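\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\def\QQ{\mathbb{Q}}
\def\Fp{\mathbb{F}_p}
\def\Sp{\mathcal{S}_p}
\def\Ap{\mathcal{A}_p}
\def\K{\mathcal{K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inndiag}{Inndiag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
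\DeclareMathOperator{\POm}{P\Omega}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{$p$-local actions on acyclic complexes and Quillen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a finite group $G$ acts on a finite-dimensional mod $p$ acyclic complex and every stabiliser has a nontrivial normal $p$-subgroup, then $O_p(G)\neq 1$. For the action on the Quillen poset this is Quillen's conjecture, and for invariant subcomplexes of the $p$-subgroup complex it was known in dimension two. Our proof is independent of the recent solution of the conjecture and of the reductions on which that solution rests. It uses Smith theory to pass to the almost simple case, settled in 1990, together with a short calculation in types $A_n$, $D_4$ and $E_6$.
\end{abstract}

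\maketitle

\section{Introduction}

Fix a prime $p$ and a finite group $G$. Denote by $\Sp(G)$ the poset of nontrivial $p$-subgroups of $G$, and by $\Ap(G)$ the subposet of those that are elementary abelian. The two posets are homotopy equivalent, and for a group of Lie type in characteristic $p$ they have the homotopy type of the building \cite{Qui78}. Many other complexes serve as substitutes for a building, such as sporadic $p$-local geometries, commuting complexes of classes of $p$-elements, and posets of Brauer pairs; see \cite{Smi11}. Their homotopy types differ, but the actions have a common feature. We call an action of $G$ on a space $X$ \emph{$p$-local} if
\[ O_p(G_x)\neq 1 \quad\text{for every } x\in X. \]

Quillen conjectured that $\Ap(G)$ is contractible only when $O_p(G)\neq 1$. Most later work concerns the rational version:

\medskip
\begin{center}
(H-QC) \quad $O_p(G)=1$ \ implies \ $\widetilde H_*(\Ap(G),\QQ)\neq 0$.
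\end{center}
\medskip

Aschbacher and Kleidman \cite{AK90} proved (H-QC) for almost simple groups in 1990. Passing from there to all finite groups took much longer. For odd $p$ it was achieved by Aschbacher--Smith \cite{AS93}, Piterman \cite{Pit21}, Piterman--Smith \cite{PS24} and D\'iaz Ramos \cite{DR}. For $p=2$, the papers \cite{Pit21,PS22,PS24,Pit24,Pit26} reduced the problem to classical components in characteristic at least $5$, and these were treated in a recent preprint of OpenAI \cite{OAI26}. This route eliminates the components of a minimal counterexample family by family, mostly by constructing explicit cycles for their extensions.

It is natural to ask whether the conjecture describes the particular poset $\Ap(G)$ or all $p$-local actions. Acyclicity alone forces little, since many finite groups act on contractible complexes without fixed points \cite{Oli75}. Piterman, Sadofschi Costa and Viruel \cite{PSV21} showed that an acyclic $2$-dimensional $G$-complex has a normal stabiliser. They deduced that $O_p(G)\neq 1$ whenever the order complex of $\Sp(G)$ has an acyclic invariant subcomplex of dimension two. Their argument uses the classification of actions on acyclic $2$-complexes by Oliver and Segev \cite{OS02}, and is specific to that dimension.

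Our main result covers every $p$-local action in every dimension. Recall that a $p$-subgroup $R$, possibly trivial, is \emph{radical} in $G$ if $R=O_p(N_G(R))$.

\begin{mainthm}\label{thm:A}
Let $G$ be a finite group and $X$ a finite-dimensional $G$-CW complex with $\widetilde H_*(X,\Fp)=0$.
\begin{enumerate}
\item If the action is $p$-local, then $O_p(G)\neq 1$.
\item More generally, every radical $p$-subgroup of $G$ is a radical $p$-subgroup of some stabiliser $G_x$. In particular, $O_p(G_x)=O_p(G)$ for some $x\in X$.
\end{enumerate}
\end{mainthm}

Thus a finite simple group has no contractible $p$-local geometry. The finiteness of $G$ is essential: the amalgam $\Sym_4 *_{D_8}\Sym_4$ of the maximal parabolic subgroups of $\PSL_3(2)$ acts $2$-locally on a tree and has no nontrivial normal $2$-subgroup.

For complexes built from $p$-subgroups we obtain the following.

\begin{mainthm}\label{thm:B}
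Let $\Delta$ be a simplicial complex whose vertices are nontrivial $p$-subgroups of $G$. Suppose that $\Delta$ is invariant under conjugation and that each simplex generates a $p$-group. If $\widetilde H_*(\Delta,\Fp)=0$, then the subgroup generated by the vertices has a nontrivial normal $p$-subgroup, and so does $G$.
\end{mainthm}

This removes the dimension hypothesis from the theorem of \cite{PSV21}. It also applies to the commuting complex of any union of classes of $p$-subgroups.

We should be precise about the relation with \cite{OAI26}. Proposition \ref{prop:smith} shows that Theorem \ref{thm:A} is equivalent to the form of Quillen's conjecture with coefficients in $\Fp$. A reader willing to use \cite{OAI26} therefore needs only that proposition to obtain Theorem \ref{thm:A}. However, the general statement is also what makes the problem tractable, and we use it to give a proof in which \cite{AK90} is the only case of the conjecture assumed. In particular, Quillen's original conjecture follows for all primes without the Quillen dimension property for any simple group. The method does not recover the rational statement (H-QC). It also still depends on the classification of finite simple groups, through \cite{AK90} and standard facts about their automorphisms.

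\subsection*{Strategy of the proof}
The main difficulty in the earlier reductions comes from elements that act as outer automorphisms on several components at once. We deal with them by making the group larger. If $N$ is normal in $G$, then $G$ acts $p$-locally on $\Sp(N)$. By Smith theory, if $\Sp(N)$ is mod $p$ acyclic then so is $\Sp(G)$. Hence a counterexample may be replaced by any group in which it is subnormal. When the outer automorphisms form a $p$-group, this turns a subdirect product of almost simple groups into their direct product, whose $p$-subgroup poset is a join.

Two things remain. First, we must remove normal $p'$-subgroups and elements that permute components. A single propagation theorem does both, by detecting a class in the homology of a subgroup with coefficients in the chain complex. Second, the $p$-elements of $\Out(L)$ may fail to generate a $p$-group. This happens only in types $A_n$, $D_4$ and $E_6$, where we exhibit elements with nonzero Lefschetz number.

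Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:smith} contains the Smith theory, and Section \ref{sec:prop} the propagation results. Section \ref{sec:simple} treats the three types above, and Section \ref{sec:proof} proves the main theorems.

\section{Preliminaries}\label{sec:prelim}

From now on all groups are finite, and $k$ is an algebraic closure of $\Fp$. A space is \emph{mod $p$ acyclic} if its reduced homology over $k$ vanishes. The empty space has homology in degree $-1$, so it is not mod $p$ acyclic.

\subsection*{Posets and simplicial complexes}
Let $\K(G)$ be the simplicial complex whose vertices are the subgroups of order $p$ of $G$, and whose simplices are the sets of pairwise commuting vertices. It is $\Aut(G)$-homotopy equivalent to $\Ap(G)$ and to $\Sp(G)$. We write $\St(G)$ for its augmented oriented chain complex over $k$. So $\St(G)$ is exact if and only if $\Sp(G)$ is mod $p$ acyclic.

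For an automorphism $g$ of $G$, let
\[ \Lambda_G(g)=\sum_i(-1)^i\operatorname{tr}\big(g,\widetilde H_i(\K(G),\QQ)\big)=\widetilde\chi(\Sp(G)^g) \]
be its reduced Lefschetz number. If $\St(G)$ is exact, then the rational homology vanishes too, and $\Lambda_G=0$. We use the following known results; see \cite{Smi11} for an account.

\begin{enumerate}[label=(F\arabic*)]
\item If $O_p(G)\neq 1$, then $\Sp(G)$ is contractible. The poset $\Sp(G_1\times G_2)$ is equivariantly homotopy equivalent to the join of $\Sp(G_1)$ and $\Sp(G_2)$ \cite{Qui78}. Hence $\St(G_1\times G_2)$ is exact only if some $\St(G_i)$ is, and Lefschetz numbers multiply up to sign.
\item If $L$ is of Lie type in characteristic $p$, then $\Sp(L)$ is $\Aut(L)$-homotopy equivalent to the building. For a $p'$-element $g\in L$, the values of the Steinberg character give $\Lambda_L(g)=\pm|C_L(g)|_p\neq 0$.
\item If $p$ divides $|G|$, the Borel construction of $\Sp(G)$ has the mod $p$ homology of $G$ \cite{Bro75,Web91,Dwy97}. Equivalently, the hyperhomology $H_*(G,\St(G))$ is zero.
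\item If a $p$-group acts on a finite-dimensional mod $p$ acyclic complex, then its fixed set is mod $p$ acyclic. This is Smith's theorem \cite[Chapter III]{Bre72}.
\item If $G$ is almost simple, then $\widetilde H_*(\Ap(G),\QQ)\neq 0$ \cite{AK90}. In particular, $\St(G)$ is not exact.
\end{enumerate}

The next congruence is the device of Robinson \cite{Rob88} that underlies \cite{AK90}.

\begin{lemma}\label{lm:robinson}
Let $c$ be a prime, $h\in\Aut(G)$ a $c'$-element, and $U\leq\Aut(G)$ a $c$-subgroup centralising $h$. If $\gen{h}\times U$ normalises no nontrivial $p$-subgroup of $G$, then $\Lambda_G(hu)\equiv -1 \pmod c$ for all $u\in U$.
\end{lemma}

\begin{proof}
Put $Y=\Sp(G)^h$. Then $\Lambda_G(hu)=\widetilde\chi(Y^u)\equiv\widetilde\chi(Y)\equiv\widetilde\chi(Y^U)=-1$ modulo $c$.
\end{proof}

\subsection*{Group theory preliminaries}
Our reference for simple groups is \cite{GLS98}. For a group $L$ of Lie type, $\Phi$ denotes the standard group of field automorphisms. We write $\PSL_n^+=\PSL_n$ and $\PSL_n^-=\PSU_n$, and similarly for other groups.

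Let $c$ be a prime and $e\geq 3$. By Zsigmondy's theorem, unless $(c,e)=(2,6)$, there is a prime $\ell$ modulo which $c$ has order $e$. We call $\ell$ a \emph{primitive prime divisor} of $c^e-1$. Note that $\ell\equiv 1\pmod e$.

The following is due to Hall and Higman \cite[Theorem B]{HH56} in characteristic $\ell$, and to Shult \cite{Shu65} otherwise.

\begin{lemma}\label{lm:HH}
Let $V$ be a finite-dimensional vector space in characteristic different from $p$. Let $x\in\GL(V)$ have prime order $\ell\neq p$ and normalise a $p$-subgroup $Q\leq \GL(V)$. If the minimal polynomial of $x$ has degree less than $\ell-1$, then $x$ centralises $Q$.
\end{lemma}

\begin{lemma}\label{lm:unipotent}
Let $L$ be a simple group of Lie type in characteristic $c\neq p$, and $U$ a Sylow $c$-subgroup of $L$. Then $U$ normalises no nontrivial $p$-subgroup of $\Aut(L)$.
\end{lemma}

\begin{proof}
Let $Q$ be a $p$-subgroup normalised by $U$. The solvable group $(Q\cap L)U$ lies in a proper parabolic subgroup by Tits' lemma. Its unipotent radical $R$ is contained in $U$, so $[Q\cap L,R]\leq Q\cap R=1$. Since $C_L(R)\leq R$, we get $Q\cap L=1$. Then $[Q,U]=1$, and $Q=1$ because $C_{\Aut(L)}(U)\leq U$. See \cite[Sections 2.6 and 3.1]{GLS98} for the facts used.
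\end{proof}

\section{Smith theory}\label{sec:smith}

The proof of the next result compares the two projections of a closed set in a product, as in \cite{Qui78,RSY90}. Leary and Nucinkis \cite[Proposition 3.5]{LN10} used Smith's theorem in a similar way for actions with stabilisers of prime power order.

\begin{proposition}\label{prop:smith}
If $G$ acts $p$-locally on a finite-dimensional mod $p$ acyclic $G$-CW complex $X$, then $\St(G)$ is exact.
\end{proposition}

\begin{proof}
Consider the double complex
\[ D_{a,b}=\bigoplus_{Q_0<\cdots<Q_a}C_b(X^{Q_a},k), \]
where the sum runs over the chains of $\Sp(G)$. One differential is cellular. The other deletes terms of the chain, using the inclusion $X^{Q_a}\subseteq X^{Q_{a-1}}$ for the last term.

Each $X^{Q_a}$ is mod $p$ acyclic by (F4), so the total complex has the homology of $\Sp(G)$. On the other hand, the chains in which a fixed cell $e$ occurs are those of $\Sp(G_e)$, which is contractible by (F1). So the total complex also has the homology of $X$.
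\end{proof}

\begin{corollary}\label{cor:up}
If $N$ is subnormal in $G$ and $\St(N)$ is exact, then $\St(G)$ is exact.
\end{corollary}

\begin{proof}
We may assume that $N$ is normal. The stabiliser in $G$ of a chain $Q_0<\cdots<Q_a$ in $\Sp(N)$ contains $Q_0$ as a normal subgroup. Hence Proposition \ref{prop:smith} applies to the order complex of $\Sp(N)$.
\end{proof}

\section{Homology propagation}\label{sec:prop}

Let $N$ be a normal subgroup of $G$. A simplex of $\K(G)$, possibly empty, is \emph{outer} if none of its vertices lies in $N$. Every simplex of $\K(G)$ is uniquely the union of an outer simplex $\sigma$, its \emph{outer part}, and a simplex of $\K(C_N(\sigma))$. So, as a graded vector space,
\begin{equation}\label{eq:decomp}
\St(G)=\bigoplus_{\sigma\text{ outer}}[\sigma]\otimes\St(C_N(\sigma)),
\end{equation}
where $[\sigma]$ is a line in degree $|\sigma|$. Filtering by $|\sigma|$ gives layers that are direct sums of the complexes on the right. This is a chain-level form of the method of Segev and Webb \cite{SW94}.

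If $\gen{\sigma}\cap N\neq 1$, this intersection is central in $C_N(\sigma)$, so the corresponding summand is exact. If $\gen\sigma\cap N=1$, then every element of $N$ that normalises $\gen\sigma$ centralises it.

The same decomposition holds over $\QQ$. For an automorphism $g$ of $G$ normalising $N$, it gives
\begin{equation}\label{eq:trace}
\Lambda_G(g)=\sum_{\sigma^g=\sigma}(-1)^{|\sigma|}\operatorname{sgn}(g|_\sigma)\,\Lambda_{C_N(\sigma)}(g).
\end{equation}
Only the terms with $O_p(C_N(\sigma))=1$ can be nonzero. Comparing this formula for two groups gives the following.

\begin{lemma}\label{lm:restrict}
Let $N\leq H$ be normal subgroups of $G$, both invariant under $g\in\Aut(G)$. Suppose that $H$ contains every $g$-invariant elementary abelian $p$-subgroup $E$ of $G$ with $O_p(C_N(E))=1$. Then $\Lambda_G(g)=\Lambda_H(g)$. \qed
\end{lemma}

The maximal choice of $E$ in the next theorem follows \cite{AS93,Pit21}. The explicit cycles of those papers are replaced by a vanishing condition in group homology.

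\begin{theorem}\label{thm:propagation}
Let $N$ be normal in $G$, with $\St(N)$ not exact. Let $E$ be maximal among the elementary abelian $p$-subgroups of $G$, possibly trivial, such that $E\cap N=1$ and $\St(C_N(E))$ is not exact. Let $\sigma$ be a set of $m$ subgroups of order $p$ generating $E$, where $|E|=p^m$. Let $M\leq N$, and let $\xi$ be a one-dimensional $kM$-module. For $\tau\subseteq\sigma$, put
\[ h(\tau)=H_*\big(C_M(\tau),\,\xi\otimes\St(C_N(\tau))\big). \]
If $h(\sigma)\neq 0$ and $h(\tau)=0$ for all $\tau\subsetneq\sigma$, then $\St(G)$ is not exact.
\end{theorem}

\begin{proof}
Write $T=H_*(M,\xi\otimes -)$. It suffices to show that $T(\St(G))\neq 0$. We construct maps $Y\to\St(G)\to Z$ whose composite is nonzero after applying $T$.

Let $Y$ be the subcomplex spanned by the simplices whose outer part is contained in an $M$-conjugate of $\sigma$. Its top layer is the quotient
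\[ Y_\sigma=\Ind_{C_M(E)}^M\big([\sigma]\otimes\St(C_N(E))\big). \]
The other layers are sums of the analogous induced complexes for the proper subsets of $\sigma$. By Shapiro's lemma and the hypothesis, $T(Y)\to T(Y_\sigma)$ is an isomorphism of nonzero spaces.

Let $Z$ be the quotient of $\St(G)$ spanned by the simplices whose outer part generates a group containing an $M$-conjugate of $E$. Let $Z_0\subseteq Z$ be the subcomplex where this group equals an $M$-conjugate of $E$. By the maximality of $E$, all layers of $Z/Z_0$ are exact, so $T(Z_0)\cong T(Z)$. Moreover,
\[ Z_0=\Ind_{C_M(E)}^M\big(D\otimes\St(C_N(E))\big). \]
Here $D$ is the chain complex of the full simplex $\K(E)$ modulo the faces that do not generate $E$, with trivial action. The composite $Y\to Z$ factors as $Y\to Y_\sigma\to Z_0\subseteq Z$, where the middle map comes from the inclusion $[\sigma]\to D$.

It remains to see that this inclusion splits. Write $\sigma=\{A_1,\dots,A_m\}$, and send a vertex $A$ of $\K(E)$ to $A_j$, where $j$ is least with $A\leq A_1\cdots A_j$. This is a simplicial retraction of $\K(E)$ onto $\sigma$. A face that maps onto $\sigma$ generates $E$, so we obtain a chain map $D\to[\sigma]$ that is the identity on $[\sigma]$. Hence $T(Y)\to T(Z)$ is injective.
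\end{proof}

In both applications we choose $\sigma$ as follows. Given a family of hyperplanes of $E$ with trivial intersection, take $m$ of them, $H_1,\dots,H_m$, with trivial intersection, and put $A_j=\bigcap_{i\neq j}H_i$. Then every proper subset of $\sigma=\{A_1,\dots,A_m\}$ is contained in some $H_i$. We say that $\sigma$ is \emph{adapted} to the family.

The first application is a mod $p$ version of the reduction to $O_{p'}(G)=1$ in \cite{AS93,Pit21}.

\begin{proposition}\label{prop:coprime}
Let $K$ be a minimal normal subgroup of $G$ of order prime to $p$. If $\St(C_G(K))$ is not exact, then neither is $\St(G)$.
\end{proposition}

\begin{proof}
Put $N=KC_G(K)$. All $p$-elements of $N$ lie in $C_G(K)$, so $\St(N)=\St(C_G(K))$ and $K$ acts trivially on this complex. Choose $E$ as in Theorem \ref{thm:propagation}. It acts faithfully on $K$.

We first find a nilpotent $E$-invariant subgroup $M\leq K$ on which $E$ acts faithfully. If $K$ is abelian, take $M=K$. Otherwise, choose one simple factor $L$ of $K$ from each $E$-orbit. The Sylow $p$-subgroups of $\Aut(L)$ are cyclic \cite[Theorem 7.1.2]{GLS98}, so $N_E(L)$ induces a group of order at most $p$ on $L$. By coprime action, $L$ is generated by $N_E(L)$-invariant Sylow subgroups. Hence there is a nontrivial one, $R_L$, with $C_E(R_L)=C_E(L)$. Take $M$ to be the product of the $E$-conjugates of the groups $R_L$.

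Now $E$ acts faithfully on the Frattini quotient $\overline M$ of $M$, and
\[ \overline M=C_{\overline M}(E)\times\prod_H\overline M_H,\qquad \overline M_H=[C_{\overline M}(H),E], \]
where $H$ runs over the hyperplanes of $E$. The hyperplanes with $\overline M_H\neq 1$ have trivial intersection. Let $\sigma$ be adapted to them. Let $\xi$ be a linear character of $\overline M$ that is trivial on $C_{\overline M}(E)$ and nontrivial on every nontrivial $\overline M_H$.

By coprime action, $C_M(\tau)$ maps onto $C_{\overline M}(\tau)$. So $\xi$ is trivial on $C_M(\sigma)$ and nontrivial on $C_M(\tau)$ for every $\tau\subsetneq\sigma$. Since $M$ is a $p'$-group acting trivially on $\St(N)$, the hypotheses of Theorem \ref{thm:propagation} hold.
\end{proof}

\begin{proposition}\label{prop:permute}
Suppose that $F^*(G)=L_1\times\cdots\times L_n$, where the $L_i$ are nonabelian simple groups of order divisible by $p$. Put $N=\bigcap_iN_G(L_i)$. If $\St(N)$ is not exact, then neither is $\St(G)$.
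\end{proposition}

\begin{proof}
Choose $E$ as in Theorem \ref{thm:propagation}. It permutes $\{1,\dots,n\}$ faithfully. Let $J$ be obtained from this set by deleting one point from each $E$-orbit. Put $M=\prod_{j\in J}L_j$ and $\xi=k$. Since $J$ contains no $E$-orbit, $C_M(E)=1$. So $h(\sigma)\neq 0$ for any choice of $\sigma$.

The hyperplanes of $E$ that contain a point stabiliser have trivial intersection. Let $\sigma$ be adapted to them. Each such hyperplane splits some $E$-orbit into $p$ orbits, and one of these lies in $J$. Hence, for $\tau\subsetneq\sigma$, the group $\gen\tau$ has an orbit $O\subseteq J$. Let $B$ be the centraliser of $\tau$ in $\prod_{j\in O}L_j$. It is normal in both $C_M(\tau)$ and $C_N(\tau)$. Its order is divisible by $p$, because $\gen\tau$ normalises a Sylow $p$-subgroup of that product.

We claim that $H_*(B,\St(C_N(\tau)))=0$; compare \cite[Proposition 6.1]{JMO92}. Apply \eqref{eq:decomp} to the normal subgroup $B$ of $C_N(\tau)$. As complexes of $kB$-modules, the layers are sums of exact complexes and of shifts of
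\[ \Ind_{C_B(\eta)}^B\St(C_B(\eta)), \]
for outer simplices $\eta$ with $\gen\eta\cap B=1$. Again $p$ divides $|C_B(\eta)|$, so the claim follows from (F3) and Shapiro's lemma.

The Lyndon--Hochschild--Serre spectral sequence for $B\trianglelefteq C_M(\tau)$ now gives $h(\tau)=0$, and Theorem \ref{thm:propagation} applies.
\end{proof}

\section{Components of type $A_n$, $D_4$ and $E_6$}\label{sec:simple}

In this section $L$ is a nonabelian simple group. When $L$ is of Lie type, it is defined over a field of order $q=c^f$, with $c$ prime. Recall that $\Out(\POm_8^+(q))$ is $\Sym_4\times\Phi$ for $q$ odd and $\Sym_3\times\Phi$ for $q$ even, and that $\Out(\PSL_3(4))\cong\Sym_3\times C_2$.

\begin{lemma}\label{lm:list}
Suppose that a subgroup $A\leq\Out(L)$ is generated by $p$-elements and is not a $p$-group. Then one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $L=\PSL_n^\eps(q)$, and $\gcd(n,q-\eps)$ has a prime divisor $r>p$;
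\item $p=2$ and $L=E_6^\eps(q)$, with $3\mid q-\eps$;
\item $p=3$ and $L=\POm_8^+(q)$, with $q$ odd;
\item $p=2$, $L=\POm_8^+(q)$, and $A$ maps onto the group $\Sym_3$ of diagram symmetries.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Out(L)$ is nonabelian, $L$ is of Lie type. We use \cite[Theorem 2.5.12]{GLS98}. If $L=\POm_8^+(q)$, then $A$ projects to a $p$-group in $\Phi$, and inspection of $\Sym_4$ gives (c) or (d).

Otherwise $\Out(L)$ is a split extension of the abelian group $D$ of diagonal automorphisms by an abelian group, and $A\leq DP$ for the Sylow $p$-subgroup $P$ of the complement. As $A$ is not a $p$-group, $P$ acts nontrivially on a Sylow $r$-subgroup of $D$ for some $r\neq p$. Automorphisms of odd order centralise the Sylow $2$-subgroup of $D$, so $r$ is odd. Then $L$ has type $A$ or $E_6$, the group $D$ is cyclic, and $p\mid r-1$.
\end{proof}

\begin{proposition}\label{prop:generic}
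Assume (a), (b) or (c) of Lemma \ref{lm:list}, and exclude the case $p=2$, $L=\PSL_3(4)$. Then there is $g\in L$ such that $\Lambda_L(g)\neq 0$ and every element of order $p$ in $C_{\Aut(L)}(g)$ lies in $L$.
\end{proposition}

\begin{proof}
\emph{Case (a).} Put $e=fr$ if $\eps=+$, and $e=2fr$ if $\eps=-$. Suppose first that $(c,e)\neq(2,6)$, and let $\ell$ be a primitive prime divisor of $c^e-1$. The integer
\[ t=\frac{q^r-\eps}{r(q-\eps)} \]
is divisible by $\ell$ and prime to $q-\eps$. Its prime divisors are congruent to $1$ modulo $2r$. Let $s$ be an element of order $t$ in the centre of a field extension subgroup $C=\GL^\eps_{n/r}(q^r)$ of $\GL_n^\eps(q)$. It has determinant $1$, and we identify it with its image in $L$. It has $r$ distinct eigenvalues $\mu^{(\eps q)^j}$, where $\mu$ has order $t$. Both $s$ and its power $s_0$ of order $\ell$ have centraliser $C$.

Modulo $\PGL_n^\eps(q)$, an automorphism of $L$ acts on eigenvalues by $x\mapsto x^{\delta c^a}$. Here $0\leq a<e/r$ and $\delta=\pm 1$, with $\delta=1$ if $\eps=-$. Suppose that the automorphism centralises $s$. Since $t$ is prime to $q-\eps$, it preserves the eigenvalues of $s$, so
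\[ \delta c^a\equiv(\eps q)^j\pmod t\quad\text{for some } j. \]
Modulo $\ell$, the element $\eps q$ generates the subgroup of order $r$ of $\gen c$. So $\delta=1$ forces $a=0$. If $\delta=-1$, reduction modulo $\ell$ shows that $f$ is even and $a-jf\equiv fr/2\pmod{fr}$. Then $t$ divides $y^r+1$, where $y=c^{f/2}$. This gives $(y^r-1)/(y-1)\leq r(y+1)$, hence $(y,r)=(2,3)$, which we have excluded. Therefore $C_{\Aut(L)}(s)$ is the image of $C$ in $\PGL^\eps_n(q)$.

If $p=c$, take $g=s$ and use (F2). Suppose that $p\neq c$. Let $U$ be a Sylow $c$-subgroup of $C$, let $u\in U$ be regular unipotent in $C$, and put $g=su$. The group $C_C(u)$ is the product of $Z(C)$ and a $c$-group. The image of $Z(C)$ in $\PGL_n^\eps(q)$ has order $rt$, which is prime to $p$ because $p<r$. So no automorphism of order $p$ centralises $g$.

Let $Q\leq L$ be a $p$-subgroup normalised by $\gen s\times U$, and let $\widetilde Q$ be the Sylow $p$-subgroup of its preimage in $\SL_n^\eps(q)$. Since $s_0$ has $r<\ell-1$ eigenvalues, Lemma \ref{lm:HH} gives $\widetilde Q\leq C$. Then $\widetilde Q\leq Z(C)$; this is clear if $n=r$, and otherwise follows from Lemma \ref{lm:unipotent} for $\PSL^\eps_{n/r}(q^r)$. Hence $Q=1$, and $\Lambda_L(g)\neq 0$ by Lemma \ref{lm:robinson}.

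Now suppose that $(c,e)=(2,6)$. Then $p=2$, and $L$ is $\PSL_n(4)$ or $\PSU_n(2)$ with $n\geq 6$. Take $g$ of order $341$ in $\SL_n(4)$, or of order $11$ in $\SU_n(2)$, acting irreducibly on a $5$-dimensional summand and trivially on a complement. None of $-1,\pm2$ is a power of $4$ modulo $341$, and $2$ is not a power of $-2$ modulo $11$. Comparing eigenvalues as before, we get $C_{\Aut(L)}(g)\leq\PGL_n^\eps(q)$. We conclude by (F2).

\smallskip
\emph{Case (b).} Let $g$ generate a cyclic maximal torus of $L$ of order $(q^6+\eps q^3+1)/3$. This order is divisible by a primitive prime divisor $\ell$ of $c^{9f}-1$ if $\eps=+$, and of $c^{18f}-1$ if $\eps=-$. When $\eps=+$ and $f$ is even, it is also divisible by a primitive prime divisor $\ell'$ of $c^{9f/2}-1$.

Let $x\in\Aut(L)$ be an involution. By \cite[Table 4.5.1 and Section 4.9]{GLS98} and the Borel--Tits theorem, there are three possibilities.
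\begin{itemize}
\item $C_L(x)$ lies in a proper parabolic subgroup, or in a subgroup of type $D_5T_1$, $A_1A_5$, $F_4$ or $C_4$ over $\mathbb F_q$. Its order is prime to $\ell$.
\item $\eps=+$ and $C_L(x)$ has type $E_6(\sqrt q)$. Its order is prime to $\ell$.
\item $\eps=+$ and $C_L(x)$ has type ${}^2E_6(\sqrt q)$. Its order is prime to $\ell'$.
\end{itemize}
So no involution of $\Aut(L)$ centralises $g$. If $c=2$, we conclude by (F2).

Let $c$ be odd, and suppose that $g$ normalises a nontrivial $2$-subgroup of $L$. Then it normalises a nontrivial elementary abelian one, which has rank at most $6$ by \cite{CS87}. An element of order $\ell$ acts nontrivially on it, since inner involutions fall under the first possibility. But $\ell\equiv 1\pmod 9$, whereas the prime divisors of $|\GL_6(2)|$ are $2,3,5,7$ and $31$. This contradiction shows that $\Lambda_L(g)=-1$.

\smallskip
\emph{Case (c).} Let $\ell\geq5$ be a primitive prime divisor of $c^{4f}-1$. Let $g\in\Omega_8^+(q)$ have order $\ell$ and a $4$-dimensional fixed space on the natural module $V$. Its other eigenvalues are $\mu^{\pm1},\mu^{\pm q}$, and it has no eigenvalue $1$ on the half-spin modules. So an automorphism of order $3$ that centralises $g$ induces no diagram symmetry. It raises eigenvalues to a power $c^a$ with $0\leq a<f$, and $c^a\in\gen q$ modulo $\ell$ forces $a=0$. Hence it lies in $\Inndiag(L)$, and so in $L$.

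If $c=3$, we conclude by (F2). Otherwise, let $U$ be a Sylow $c$-subgroup of $\Omega(C_V(g))\cong\PSL_2(q^2)$. Let $Q\leq\Omega_8^+(q)$ be a $3$-subgroup normalised by $\gen g\times U$. The group $Q\gen g$ has odd order prime to $c$. So its nontrivial absolutely irreducible constituents on $V$ have odd degree and are not self-dual, and therefore have degree at most $3$. By Lemma \ref{lm:HH}, $g$ centralises $Q$. Thus $Q\leq\GU_1(q^2)\times\mathrm O_4^-(q)$. Since $3\nmid q^2+1$, we get $Q\leq\PSL_2(q^2)$, and $Q=1$ by Lemma \ref{lm:unipotent}. Lemma \ref{lm:robinson} gives $\Lambda_L(g)\neq0$.
\end{proof}

It remains to treat $p=2$ and $L=\POm_8^+(q)$ or $\PSL_3(4)$. For these groups, let $\theta:\Aut(L)\to\Sym_3$ be the epimorphism given by the first direct factor of $\Out(L)$. Let $\widehat L\leq\Aut(L)$ be the preimage of the Sylow $2$-subgroup of the second factor. Note that $\widehat L/L$ is cyclic and central in $\Out(L)$.

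\begin{proposition}\label{prop:triality}
Let $p=2$, and let $L$ be $\PSL_3(4)$ or $\POm_8^+(q)$ with $c\neq 3$. Let $y\in\Aut(L)$ map to an element of order dividing $3$ in the first factor of $\Out(L)$. Then there is $g\in Ly$ such that:
\begin{enumerate}
\item $\Lambda_{\widehat L}(g)\neq 0$;
\item every $2$-subgroup of $\ker\theta$ centralised by $\gen g\cap L$ lies in $\widehat L$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $c=2$, then $\widehat L$ contains every $2$-subgroup of $\ker\theta$, so (2) is automatic.

Let $L=\PSL_3(4)$. The coset $Ly$ lies in $\PGL_3(4)$ and contains an element $g$ of order $7$ or $21$. The involutions in $\widehat L\setminus L$ are graph-field automorphisms, with centraliser of order $72$ in $L$. So none of them commutes with $g$, and $\Lambda_{\widehat L}(g)=\Lambda_L(g)$ by \eqref{eq:trace}. This equals $-1$, since $g$ fixes no point or line.

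Now let $L=\POm_8^+(q)$, and let $\gamma$ be the standard triality automorphism. After conjugating in $\Aut(L)$, we may assume that $y=1$ or $y=\gamma$.

Suppose that $c=2$, and take $g=y$. Then $C_L(g)=\mathbf H(q)$, where $\mathbf H$ is $D_4$ or $G_2$. Let $a=12$ or $6$ be the number of positive roots of $\mathbf H$. The parabolic subgroups normalised by $g$ form the building of $\mathbf H(q)$, so $\Lambda_L(g)=-q^a$. If $f$ is odd, then $\widehat L=L$ and we are done. If $f$ is even, the involutions in $\widehat L\setminus L$ that commute with $g$ are the $\mathbf H(q)$-conjugates of the standard field involution \cite[Proposition 4.9.1]{GLS98}. So \eqref{eq:trace} gives
\[ \Lambda_{\widehat L}(g)=-q^a+|\mathbf H(q):\mathbf H(\sqrt q)|\,q^{a/2}>0. \]

Suppose that $c\geq5$. Let $U$ be the standard Sylow $c$-subgroup of $L$, and put $U_0=C_U(\gamma)$. Number the simple roots so that the central node is $2$. The element $u=x_1(1)x_3(1)x_4(1)x_2(1)\in U_0$ is regular unipotent and is fixed by $\Phi$. Its centraliser in $\Inndiag(L)$ lies in $U$. So its centraliser in $\ker\theta=\Inndiag(L)\Phi$ is $C_U(u)\Phi$. Take $g=yu$. Then $\gen g\cap L=\gen u$, and (2) follows.

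By Lemma \ref{lm:robinson}, (1) will follow if every $2$-subgroup $Q\leq\widehat L$ normalised by $U_0$ is trivial. Let $\widetilde Q$ be the preimage of $Q\cap L$ in $\Omega_8^+(q)$, acting on the natural module $V$. Let $1\neq z\in U_0$ lie in the highest root subgroup. Since $(z-1)^2=0$, Lemma \ref{lm:HH} shows that $z$ centralises $\widetilde Q$. Hence $\widetilde Q\gen u$ preserves the series
\[ 0<[V,z]<C_V(z)<V, \]
whose factors have dimensions $2$, $4$ and $2$. The middle factor is a nondegenerate orthogonal space, so $u$ has Jordan blocks of size at most $3$ on each factor. By Lemma \ref{lm:HH} again, the $2$-group $[\widetilde Q,u]$ acts trivially on each factor, and so is trivial. Thus $Q\cap L\leq C_L(u)\leq U$, and $Q\cap L=1$.

It follows that $Q$ centralises $U_0$, so $Q\leq C_U(u)\Phi$. An involution in this group acts on $U/[U,U]$ as the field involution. It therefore cannot centralise the root subgroup $x_2(\mathbb F_q)\leq U_0$. Hence $Q=1$.
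\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

We first prove that $\St(G)$ is not exact when $O_p(G)=1$. Suppose that $G$ is a counterexample of least order.

\subsection*{Step 1: the components are normal}
The subgroup generated by the $p$-elements of $G$ is again a counterexample, so it equals $G$.

Suppose that $G$ has a minimal normal subgroup $K$ of order prime to $p$. If $K$ is central, then $\Sp(G)\cong\Sp(G/K)$ and $O_p(G/K)=1$, contrary to minimality. Otherwise $C_G(K)$ is a proper normal subgroup. Then $\St(C_G(K))$ is not exact, contrary to Proposition \ref{prop:coprime}.

Hence $O_{p'}(G)=1$, and $N=F^*(G)$ is a direct product $\prod_{i\in I}L_i$ of nonabelian simple groups of order divisible by $p$. By minimality and Proposition \ref{prop:permute}, each $L_i$ is normal. Thus
\[ N\leq G\leq\prod_{i\in I}\Aut(L_i). \]
Let $G_i$ be the projection of $G$ to $\Aut(L_i)$. It is generated by $p$-elements.

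\subsection*{Step 2: separating the components}
Let $J$ be the set of those $i$ for which $G_i/L_i$ is a $p$-group. Let $G^\circ$ be the projection of $G$ to $\prod_{i\notin J}\Aut(L_i)$, and put
\[ G^+=G^\circ\times\prod_{i\in J}G_i. \]
The kernel of $G\to\prod_{i\in J}G_i/L_i$ is $(G\cap G^\circ)\times\prod_{i\in J}L_i$. This subgroup is normal in $G^+$, and the quotient is a $p$-group. So $G$ is subnormal in $G^+$, and $\St(G^+)$ is exact by Corollary \ref{cor:up}.

By (F1) and (F5), $\St(G^\circ)$ is exact. Since $O_p(G^\circ)=1$, minimality gives $J=\emptyset$. Therefore Lemma \ref{lm:list} applies to every $G_i/L_i$.

\subsection*{Step 3: enlarging the group}
Write $I=I_1\cup I_2\cup I_3$ as follows. The set $I_1$ indexes the components covered by Proposition \ref{prop:generic}, and $I_2$ those covered by Proposition \ref{prop:triality}. The set $I_3$ indexes the remaining ones, for which $p=2$ and $L_i=\POm_8^+(3^f)$. If $p$ is odd, then $I=I_1$. For $i\in I_2\cup I_3$, the map $\theta$ sends $G_i$ onto $\Sym_3$.

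Put
\[ \widehat G=G\cdot\prod_{i\in I_2}\widehat L_i. \]
Since $\widehat L_i/L_i$ is central in $\Out(L_i)$, the group $G$ is normal in $\widehat G$. By Corollary \ref{cor:up}, $\St(\widehat G)$ is exact. We will reach a contradiction by finding $g\in\widehat G$ with $\Lambda_{\widehat G}(g)\neq0$.

\subsection*{Step 4: choosing the element $g$}
Let $C=\widehat G\cap\prod_{i\in I_2\cup I_3}\Aut(L_i)$, a normal subgroup of $\widehat G$. The maps $\theta$ combine to give $\theta:\widehat G\to\prod_{i\in I_2\cup I_3}\Sym_3$. Put
\[ W=\theta(C)\cap\prod_{i\in I_2\cup I_3}\Alt_3,\qquad P=\theta(C)/W. \]

The elementary abelian $2$-group $P$ acts faithfully on $W$. Indeed, suppose that $x\in C$ maps to a transposition in the $i$th coordinate. Take $x'\in\widehat G$ mapping to a $3$-cycle there. Then $\theta([x,x'])\in W$ has nontrivial $i$th coordinate, which $x$ inverts.

Decompose the $\mathbb F_3$-space $W$ into weight spaces for $P$, and let $w\in W$ have a nonzero component in each of them. Then $C_P(w)=1$. Choose a $3$-element $y\in C$ with $\theta(y)=w$. We define $g=(g_i)_{i\in I}$ in the coset $Ny$ as follows.
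\begin{itemize}
\item For $i\in I_1$, take $g_i\in L_i$ from Proposition \ref{prop:generic}.
\item For $i\in I_2$, take $g_i\in L_iy_i$ from Proposition \ref{prop:triality}. That result applies because $G_i\widehat L_i$ is generated by $2$-elements, so the $3$-element $y_i$ has trivial image in the second factor of $\Out(L_i)$.
\item For $i\in I_3$, take $g_i=y_i$.
\end{itemize}

\subsection*{Step 5: the Lefschetz number of $g$}
Put $C_3=\widehat G\cap\prod_{i\in I_3}\Aut(L_i)$, and consider the normal subgroup
\[ H=\prod_{i\in I_1}L_i\times\prod_{i\in I_2}\widehat L_i\times C_3 \]
of $\widehat G$. Let $E\leq\widehat G$ be a $g$-invariant elementary abelian $p$-subgroup with $O_p(C_N(E))=1$. We show that $E\leq H$.

Let $E_i$ be the projection of $E$ to $\Aut(L_i)$. The group $E_i\cap L_i$ is central in $C_N(E)$, so it is trivial. Since $g_i$ normalises $E_i$, it follows that $\gen{g_i}\cap L_i$ centralises $E_i$. For $i\in I_1$, Proposition \ref{prop:generic} now gives $E_i=1$. Hence $E\leq C$.

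Next, $w$ normalises the $2$-group $\theta(E)$, so $[\theta(E),w]\leq\theta(E)\cap W=1$. As $C_P(w)=1$, we get $\theta(E)=1$. Proposition \ref{prop:triality}(2) then gives $E_i\leq\widehat L_i$ for $i\in I_2$. Thus $E\leq H$.

By Lemma \ref{lm:restrict} and (F1),
\[ \Lambda_{\widehat G}(g)=\Lambda_H(g)=\pm\prod_{i\in I_1}\Lambda_{L_i}(g_i)\cdot\prod_{i\in I_2}\Lambda_{\widehat L_i}(g_i)\cdot\Lambda_{C_3}(g). \]
The factors in the two products are nonzero by construction. If $I_3=\emptyset$, the last factor is $-1$. Otherwise, $g$ acts on $C_3$ as a $3$-element. It therefore lies in a $3$-subgroup of $\Aut(C_3)$ that contains a Sylow $3$-subgroup of each $L_i$, $i\in I_3$. By Lemma \ref{lm:unipotent}, this $3$-group normalises no nontrivial $2$-subgroup of $C_3$. So $\Lambda_{C_3}(g)\equiv-1\pmod3$ by Lemma \ref{lm:robinson}.

Hence $\Lambda_{\widehat G}(g)\neq0$, contrary to Step 3. We have proved that $\St(G)$ is not exact for any group $G$ with $O_p(G)=1$.

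\subsection*{Final step: arbitrary actions}
Part (1) of Theorem \ref{thm:A} now follows from Proposition \ref{prop:smith}.

For part (2), let $R$ be radical in $G$. The group $N_G(R)/R$ has no nontrivial normal $p$-subgroup, and it acts on $X^R$, which is mod $p$ acyclic by (F4). By part (1), there is $x\in X^R$ with $O_p(N_{G_x}(R)/R)=1$. That is, $R$ is radical in $G_x$. Taking $R=O_p(G)$ gives the last assertion.

For Theorem \ref{thm:B}, let $G_0$ be the normal subgroup of $G$ generated by the vertices of $\Delta$. Consider a simplex $\sigma_0\subset\cdots\subset\sigma_a$ of the barycentric subdivision. The centre of the $p$-group $\gen{\sigma_a}$ fixes this simplex and is normal in its stabiliser in $G_0$. So $G_0$ acts $p$-locally, and Theorem \ref{thm:A} gives $1\neq O_p(G_0)\leq O_p(G)$. \qed

\end{document}
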